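\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Qd}{\mathrm{Qd}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\title[The rank conjecture fails in every rank at least three]{The Benson--Carlson rank conjecture fails\\ in every rank at least three}
\author{Claude}
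\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $r\geq3$ we construct a finite group of rank $r$ that does not act freely on any finite-dimensional complex homotopy equivalent to a product of $r$ spheres. This disproves the conjecture of Benson and Carlson in each of these ranks. The proof assigns to subgroups certain marks, which are invariant under conjugation and behave like dimensions of fixed spheres, although the action has no fixed points. Our main tool is a congruence that a Weyl group imposes on a mark.
\end{abstract}
\maketitle

\section{Introduction}
The rank of a finite group $G$ is the largest $r$ such that $G$ contains $(\Z/p)^r$ for some prime $p$. By Swan \cite{Swan}, a group of rank one acts freely on a finite complex homotopy equivalent to a sphere. Benson and Carlson \cite{BC} proved an analogue for chain complexes in all ranks. They conjectured that a group of rank $r$ acts freely on a finite complex homotopy equivalent to a product of $r$ spheres.

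\begin{mainthm}\label{A}
For every $r\geq3$ there is a finite group of rank $r$ that does not act freely on any finite-dimensional CW complex homotopy equivalent to $S^{n_1}\times\dots\times S^{n_r}$, for any $n_1,\dots,n_r\geq1$.
\end{mainthm}

Fewer spheres are then excluded too, since we may add factors with trivial action. Our groups have $2$-rank three, so the construction does not apply to $r=2$.

The conjecture holds for $p$-groups of rank two (Adem--Smith \cite{AS}), and for groups of rank two that involve no $\Qd(p)=(\Z/p)^2\rtimes\SL_2(p)$ with $p$ odd (Jackson \cite{Jackson}). It also holds for $p$-groups of rank three with $p$ odd (Klaus \cite{Klaus}). It is recorded as open in \cite{RSY}. The closest negative result is due to Okay and Yal\c c\i n \cite{OY}: there is no mod $p$ spherical fibration over $B\Qd(p)$ with effective Euler class. This rules out the method of Adem and Smith for that group, but it does not rule out an action. An action only provides such a fibration over a finite skeleton.

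\medskip
Part of our argument resembles Reeh's treatment of fusion-stable sets \cite{Reeh}. He records a set by its marks, the numbers of fixed points, and stability says that conjugate subgroups have equal marks. A subgroup is studied by moving it to a conjugate whose Weyl group in the Sylow subgroup is as large as possible. The action of this Weyl group on the fixed points gives a congruence, which stability carries back to the whole conjugacy class. In particular, a mark is divisible by the order of that Weyl group if the marks of the larger subgroups vanish.

We prove a similar congruence for spheres. Suppose that the lowest reduced mod $p$ cohomology group of a $G$-space is $\F_p$, in odd degree, with trivial action. The transgression of a generator is the \emph{Euler class}. Suppose that it is not nilpotent on an elementary abelian subgroup $V$. The \emph{mark} $\Phi_A$ of a hyperplane $A<V$ is the multiplicity, in the polynomial part of the Euler class of $V$, of the linear form with kernel $A$. For the unit sphere of a complex representation it is the dimension of the subspace fixed by $A$.

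\begin{mainthm}\label{B}
Let $p$ be an odd prime, $P$ a finite group of exponent $p$, and $A$ a central subgroup with $P/A\cong(\Z/p)^2$. Let $n$ be odd and $t\geq0$. Let $X$ be a $P$-space of finite type that has the mod $p$ cohomology of $S^n$ in degrees at most
\[(n+2)\,p^{4(p+1)p^t+1}.\]
Suppose that the Euler class is not nilpotent on any of the $p+1$ subgroups $V$ with $A<V<P$. Then $\Phi_A$ does not depend on $V$, and it is divisible by $p^t$.
\end{mainthm}

The use of Lannes' functor to assign dimensions to homotopy fixed points comes from \cite{OY}, where it is credited to Grodal and Smith. Theorem \ref{B} needs only a finite range of degrees. That range is exponential in $p^t$, so we need a second result that makes it available.

Fix $r\geq3$, and call a prime \emph{large} if it exceeds $(r+1)!$. A \emph{free complex of type $(n_1,\dots,n_r)$} is a finite-dimensional free $G$-CW complex homotopy equivalent to $\prod S^{n_i}$, where $1\leq n_1\leq\dots\leq n_r$.

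\begin{mainthm}\label{C}
Let $\ell,\nu$ be large primes with $\nu\mid\ell-1$, and put $V=\F_\ell^r$. Let $T\leq\GL(V)$ be transitive on lines and contain the scalars of order $\nu$. There are constants $c,M_0>0$ with the following property.

Let $X$ be a free $(V\rtimes T)$-complex of type $(2a_1-1,\dots,2a_r-1)$, with trivial action on cohomology. Suppose that all $a_i$ are divisible by an integer $M\geq M_0$ that is prime to $\ell$ and divisible by $\ell^d-1$ for $1\leq d\leq r$. Then $a_2\geq\exp(ca_1)$.
\end{mainthm}

Steenrod closed ideals were used to restrict actions of this kind by Oliver \cite{Oliver}, and classified for $A_4$ by R\"uping, Stephan and Yal\c c\i n \cite{RSY}. The exponential in Theorem \ref{C} comes from Morava $E$-theory. Its model is the condition $\ell^{i-1}\mid j$ for the ideal $(\ell^i,v_1^j)$ to be invariant, see \cite{MRW}.

The group in Theorem \ref{A} is a product of three groups, each of rank $r$ at a different prime. One forces $M\mid a_1$ for a huge $M$ prime to $p$. Another forces the gap of Theorem \ref{C}. In the third, Theorem \ref{B} applies to a conjugate of every hyperplane of a suitable $V$. This makes $a_1$ divisible by a power of $p$ comparable to $a_1$, which leaves no room for $M$.

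\section{Products of spheres}
In this section we show that a suitable group forces all the spheres to be odd, with highly divisible $n_i+1$. Related arguments at large primes appear in \cite{Hanke}.

Let $B_r$ be the least common multiple of the orders of the torsion elements of $\GL_{2^r}(\Z)$. It has no large prime factor. An element of order prime to $B_r$ acts trivially on the cohomology of a product of $r$ spheres.

For an elementary abelian $q$-group $V$ with $q$ odd, we write $H^*(V;\F_q)=S(V)\otimes\Lambda(V^*)$. Here $S(V)$ is a polynomial ring, and a form of degree $a$ has cohomological degree $2a$. The \emph{polynomial part} $\bar f$ of a class $f$ is its image modulo nilpotents.

\begin{prop}\label{regular}
Let $q$ be large, $V=(\Z/q)^r$, and $X$ a free $V$-complex of type $(2a_1-1,\dots,2a_r-1)$. Then
\[H^*(X/V;\F_q)=H^*(V)/I,\qquad I=(f_1,\dots,f_r),\quad f_j\in H^{2a_j}(V),\]
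and $\bar f_1,\dots,\bar f_r$ is a regular sequence. If the action extends to a group that normalizes $V$ and acts trivially on $H^*(X)$, this group acts trivially on $I/H^{>0}(V)I$.
\end{prop}

\begin{proof}
Put $k=\F_q$ and $n_j=2a_j-1$. Let $\mathcal A=C^*(X;k)$, an $E_\infty$-algebra with $V$-action, and write $H^*(\mathcal A)=\Lambda(s_1,\dots,s_r)$. We construct increasingly filtered $E_\infty$-algebras $\mathcal B_j\to\mathcal A$ with $V$-action, starting with $\mathcal B_0=k$. The stage $C_j=F_{2^j-1}\mathcal B_j$ will have cohomology $\Lambda(s_1,\dots,s_j)$.

The cofibre $\mathcal A/C_{j-1}$ has no cohomology below degree $n_j$. So $s_j$ gives an equivariant map $\varphi_j\colon k[-n_j-1]\to C_{j-1}$, together with a nullhomotopy in $\mathcal A$. Attach an $E_\infty$-cell along $\varphi_j$ in filtration $2^{j-1}$. The associated graded algebra of $\mathcal B_j$ is then free on $j$ odd classes, of weights $1,2,\dots,2^{j-1}$. In weights below $q$ it is an exterior algebra, and $q>2^r$.

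Hence $H^*(C_j)$ has dimension at most $2^j$. It maps onto $\Lambda(s_1,\dots,s_j)$, as required. Multiplication by the new cell gives $C_{j-1}[-n_j]\simeq C_j/C_{j-1}$, so there are equivariant triangles
\[C_{j-1}[-n_j-1]\to C_{j-1}\to C_j .\]
Since $H^*(V;C_r)=H^*(X/V)$ is bounded, descending induction gives $\dim H^i(V;C_j)=O(i^{r-j-1})$.

Suppose that $H^*(V;C_{j-1})=H^*(V)/(f_1,\dots,f_{j-1})$. The first map in the triangle is then multiplication by a class $f_j$. The bound on its cokernel shows that $S(V)/(\bar f_1,\dots,\bar f_j)$ has Krull dimension at most $r-j$. So $\bar f_1,\dots,\bar f_j$ is regular. Filtering by exterior degree shows that $f_1,\dots,f_j$ is regular, and the induction continues.

Finally, the natural map $I=H^*(BV,X_{hV})\to\widetilde H^{*-1}(X)$ kills $H^{>0}(V)I$. It sends $f_j$ to $\pm s_j$ modulo $\Lambda(s_1,\dots,s_{j-1})$. It therefore embeds $I/H^{>0}(V)I$ in $H^*(X)$.
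\end{proof}

\begin{prop}\label{odd}
Let $q,\nu$ be large primes with $\nu\mid q-1$. Let $H=V\rtimes\Z/\nu$, where $\Z/\nu$ acts on $V=(\Z/q)^r$ by scalars. If $X$ is a free $H$-complex of type $(n_1,\dots,n_r)$, then all $n_i$ are odd.
\end{prop}

\begin{proof}
Put $k=\F_q$. We begin with an algebraic claim.

\emph{Let $C$ be a complex of $kH$-modules whose cohomology has trivial composition factors and Poincar\'e polynomial $\prod_{i=1}^s(1+z^{m_i})$, with $s\leq r$. Suppose that $H^*(V;C)$ is bounded and that every odd $m_i$ exceeds $r!$. Then $r$ of the $m_i$ are odd.}

Write $kV=k[z_1,\dots,z_r]/(z_i^q)$, with eigenvectors $z_i$ for $\Z/\nu$. In the resulting internal grading of $H^*(V)$, the exterior generators have degree $1$ and the polynomial generators have degree $q$. Hence the $A_\infty$-operations on $H^*(V)$ of arity strictly between $2$ and $q$ vanish.

Now $C$ is an iterated extension of $2^s<q$ shifts of $k$. It is therefore a twisted complex over the invariant part of this $A_\infty$-algebra \cite{Keller}, and only the ordinary product occurs in it. So $H^*(V;C)$ is the cohomology of a free differential $H^*(V)$-module whose differential has invariant entries. It has a basis $b_J$, $J\subseteq\{1,\dots,s\}$, with degrees $m_J=\sum_{i\in J}m_i$.

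This module becomes contractible on inverting any polynomial generator. So its reduction $\overline C$ modulo the exterior generators has finite-dimensional cohomology. If $b_{J'}$ occurs in $db_J$ in $\overline C$, its coefficient has degree divisible by $\nu$, and hence
\[m_J-m_{J'}+1\equiv0\pmod\nu .\]
Consider the linear equations $\delta_J-\delta_{J'}+1=0$ for all such pairs, where $\delta_J=\sum_{i\in J}\delta_i$. They are solvable modulo $\nu$, and all minors of the augmented matrix have absolute value less than $\nu$. So they have a rational solution, and we may take $|\delta_i|\leq r!$.

Put $\omega_i=(m_i-\delta_i)/2$. Give $b_J$ the weight $\sum_{i\in J}\omega_i$ and the polynomial generators the weight $1$. The differential of $\overline C$ preserves weight. Taking Euler characteristics, we see that
\[\prod_i\bigl(1+(-1)^{m_i}z^{\omega_i}\bigr)\Big/(1-z)^r\]
is a finite sum of rational powers of $z$. Since $\omega_i\neq0$ for odd $m_i$, the numerator vanishes at $z=1$ to order equal to the number of odd $m_i$. This proves the claim.

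To apply it we must remove the small odd spheres. Note that $H^j(H;k)=0$ for $0<j<2\nu-r$. If there are $b$ circles, this vanishing shows that the homomorphism $\pi_1X\to\Z_q^b$ extends to $\pi_1(X_{hH})$. Let $\mathcal A$ be the colimit of the cochain algebras of the associated $(\Z/q^j)^b$-covers of $X$. It has an $H$-action, and $H^*(V;\mathcal A)$ is bounded. Non-equivariantly it is the cochain algebra of $\prod_{n_i>1}S^{n_i}$.

If $n_i$ is odd and $3\leq n_i\leq r!$, the same vanishing shows that the class of $S^{n_i}$ is equivariant. So $\mathcal A$ is a module over the free $E_\infty$-algebra $R$ on a class $\sigma$ of degree $n_i$. Give $\sigma$ weight one. Form an $R$-module with cells $y_0,\dots,y_{r!}$, where $y_j$ has weight $j$ and kills $\sigma y_{j-1}$. This is possible because $R$ is exterior in weights below $q$.

Tensoring $\mathcal A$ over $R$ with this module replaces the factor $1+z^{n_i}$ of the Poincar\'e polynomial by $1+z^{n_i+r!(n_i-1)}$. Do this for all such $i$ at once. The result is built from finitely many shifts of $\mathcal A$, and the claim applies to it. So there were no circles and no even spheres.
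\end{proof}

\begin{cor}\label{div}
Let $M$ be divisible by a large prime, and let $q\equiv1\pmod{MB_r}$ be prime. Put $G_M=(\Z/q)^r\rtimes\Z/MB_r$, with the action by scalars. The type of any free $G_M$-complex is $(2a_1-1,\dots,2a_r-1)$ with $M\mid a_i$ for all $i$.
\end{cor}

\begin{proof}
The spheres are odd by Proposition \ref{odd}. A scalar $\zeta$ of order $M$ is a $B_r$-th power, so it acts trivially on cohomology. It multiplies $\bar f_i$ by $\zeta^{\pm a_i}$, and Proposition \ref{regular} gives $M\mid a_i$.
\end{proof}

\section{Transitive groups}
Here we prove Theorem \ref{C}, and we keep its hypotheses. Steenrod operations first show that the ratios $a_{j+1}/a_j$ are large. Morava $E$-theory then turns the first of these gaps into an exponential one.

Choose the classes $f_j$ of Proposition \ref{regular} invariant under the scalars of order $\nu$. Since $\nu\mid a_j$ and $\nu>r$, they are polynomials. From now on $I$ denotes the ideal that they generate in $S(V)$, and degrees are polynomial degrees. The ideal $I$ is stable under the algebra $\cP$ of reduced powers. The group $T$ fixes each $f_j$ modulo the generators of lower degree.

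\subsection{Steenrod operations}
We use the Milnor basis $P^R$ of $\cP$ and the dual monomials $\xi^R$ \cite{Milnor}. Let $Q_k^j$ be dual to $\xi_k^{\ell^j}$. It has degree $\ell^j(\ell^k-1)$. The operation $\theta_k=Q_k^0$ is the derivation $\sum x_i^{\ell^k}\partial_i$, and we let $\theta_0$ be the Euler derivation.

Let $\cP_t$ be the subalgebra generated by the $P^n$ with $n<\ell^t$. It is spanned by the $P^R$ with $R_k<\ell^{t+1-k}$ for all $k$. An element is \emph{$\cP_t$-invariant} if the operations of positive degree in $\cP_t$ kill it.

For an $\F_\ell$-space $W$ of dimension $d$, let $L_W$ be the product of one linear form for each hyperplane. Let $\Pi_W$ be the product of all nonzero linear forms, a scalar multiple of $L_W^{\ell-1}$. By Dickson's theorem, $\GL(W)$ has no invariants of positive degree below $\ell^d-\ell^{d-1}$.

\begin{lem}\label{frob}
Suppose $d\leq t+1$. A nonzero homogeneous $\cP_t$-invariant rational function on $W$ has the form $(L_W^c\,h^\ell)^{\ell^{t+1-d}}$, with $0\leq c<\ell$.
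\end{lem}

\begin{proof}
The derivations $\theta_1,\dots,\theta_d$ form a basis of the derivations of the function field, and $Q_k^j(g^{\ell^j})=(\theta_kg)^{\ell^j}$. So the function equals $g^{\ell^{t+1-d}}$, where $g$ is killed by $\theta_1,\dots,\theta_{d-1}$. These derivations also kill $L_W$, and $\deg L_W\equiv1\pmod\ell$. Choose $c\equiv\deg g$. Then $g/L_W^c$ is killed by the basis $\theta_0,\dots,\theta_{d-1}$, so it is an $\ell$-th power.
\end{proof}

Put $e=(\ell-1)\ell^t$. A \emph{cocycle} on $W$ is a degree-preserving linear map $\eta\colon\cP^{<2e}\to S(W)$ that vanishes in degrees below $e$ and satisfies $\eta(\theta\theta')=\theta\eta(\theta')$ for $\theta'$ of positive degree. A cocycle vanishes on $\cP_t$. Put $b_k=\eta(Q_k^{t+1-k})$ for $k\leq t+1$, and $b_k=0$ for $k>t+1$. The form $b_1$ determines $\eta$.

\begin{lem}\label{cocycle}
If $b_d=0$ and $b_1$ is constant on $W\smallsetminus0$, then $\eta=0$.
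\end{lem}

\begin{proof}
The rule $P^{\ell R}\mapsto\eta(P^R)^\ell$, extended by zero, is a cocycle for $t+1$. So we may assume $t\geq d$. For $0<n\leq\ell^{t-1}$, Milnor's product formula gives
\[[Q_k^{t+1-k},P^n]\equiv P^{n-\ell^{t-k}}Q_{k+1}^{t-k}\pmod{\cP_t},\]
where the right side is zero if $k=t+1$ or $n<\ell^{t-k}$. Hence $b_k$ is $\cP_t$-invariant whenever $b_{k+1}=0$.

Consider any nonzero cocycle, and let $k$ be largest with $b_k\neq0$. Apply Lemma \ref{frob} to the restrictions of $b_k$ and compare degrees. We find that $k\leq d$, and that
\[b_k|_U=c(U)\,\Pi_U^{\ell^{t+1-k}},\qquad c(U)\in\F_\ell,\]
for each subspace $U$ of dimension $k$. On a subspace $U'$ of dimension $d'>k$, the form $b_k$ is an $\ell^{t+2-d'}$-th power. If it vanishes on all hyperplanes of $U'$, it is divisible by $L_{U'}^{\ell^{t+2-d'}}$, whose degree exceeds $\deg b_k$. It follows that \emph{the function $c$ is not identically zero}.

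Next we show that
\begin{equation}\label{sumzero}
\sum\nolimits_Uc(U)=0\qquad\text{if }k<d .
\end{equation}
Take $U_-\subset U_+$ of dimensions $k-1$ and $k+1$, and write $b_k|_{U_+}=h^{\ell^{t+1-k}}$. Let $v$ range over a complement of $U_-$ in $U_+$, and let $y$ be a generic point of $U_-$. The coefficient of $s^{\ell-1}$ in $h(sv+y)$ is a form of degree $\ell-1$ in $v$, so its values on $\F_\ell^2$ sum to zero. For $v\neq0$ it equals $-c(U_-+\F_\ell v)\Pi_{U_-}(y)^\ell$. Hence $c$ sums to zero over the spaces between $U_-$ and $U_+$. Each $U$ lies in a number of such pencils that is $1$ modulo $\ell$, and \eqref{sumzero} follows.

Let $\sigma(U)$ be the sum of the values of $b_1$ on the lines of $U$. We claim that every cocycle on $W$ satisfies
\[b_d=\epsilon_d\,\sigma(W)\,\Pi_W^{\ell^{t+1-d}},\]
with a constant $\epsilon_d\neq0$. We use induction on $d$. If $b_d=0$ and $\eta\neq0$, then $k<d$, and
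\[\sigma(W)=\sum\nolimits_U\sigma(U)=\epsilon_k^{-1}\sum\nolimits_Uc(U)=0 .\]
So $\sigma(W)$ is a fixed multiple of the coefficient of $\Pi_W^{\ell^{t+1-d}}$ in $b_d$. To see that the multiple is not zero, put $m=\ell^{t+1-d}$ and consider $\theta\mapsto\theta(L_W^m)/L_W^m$ in positive degrees. This is a cocycle, by Dickson's theorem and the Cartan formula, and its $b_1$ equals $1$ on every line. The claim follows.

Under the hypotheses of the lemma we get $\sigma(W)=0$. Since $b_1$ is constant, it vanishes on every line. Then $\sigma(U)=0$ for all $U$, so $c$ is identically zero. This is impossible for $\eta\neq0$.
\end{proof}

\begin{prop}\label{ratio}
Let $\rho>\ell$, and suppose $M\geq2\rho\ell^r$. Then $a_{j+1}\geq\rho a_j$ for all $j$, and $f_1$ is a scalar multiple of a power of $L_V$.
\end{prop}

\begin{proof}
Let $j<r$ and $d=r-j+1$. Assume inductively that $f_1,\dots,f_{j-1}$ vanish on all subspaces of dimension $d$, and that $a_j\geq\rho a_{j-1}$ if $j>1$. Fix such a subspace $W$, and write $L=L_W$ and $\kappa_i=a_i/\deg L$. The forms $f_j,\dots,f_r$ restrict to a regular sequence generating a $\cP$-stable ideal $J\subset S(W)$. The module $\cN=J/J^2$ is free over $S(W)/J$ on these forms. Its coefficients of degree below $a_j$ may be regarded as polynomials.

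Let $\cN_{\leq a}$ be generated by the $f_i$ with $a_i\leq a$. Call an operation \emph{standard} if it preserves this filtration and acts on the multiples of each $f_i$ in $\cN_{\leq a_i}/\cN_{<a_i}$ as it does on the multiples of $L^{\kappa_i}$. The standard operations form a subalgebra. We first show:
\begin{equation}\label{standard}
\text{if $\cP_t$ is standard and $2e\leq a_j$, then $\cP_{t+1}$ is standard.}
\end{equation}

For the generic automorphism $g=\sum\xi^RP^R$, write $g(f_i)=\sum A_{ii'}(g)f_{i'}$. Then $A(gh)=g(A(h))A(g)$. For $a_{i'}\geq a_i$ put
\[Z_{ii'}(g)=A_{ii'}(g)-\delta_{ii'}\,g(L^{\kappa_i})/L^{\kappa_i}.\]
These entries have no terms of $\xi$-degree below $e$. We work modulo $\xi$-degree $2e$, so their products vanish. Suppose that some entry is nonzero, and choose one with $a_{i'}-a_i$ maximal. By maximality, the product rule for $A$ shows that
\[\eta(g)=Z_{ii'}(g)\,L^{\kappa_{i'}}/g(L^{\kappa_i})\]
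satisfies $\eta(gh)=\eta(g)+g\eta(h)$. Its coefficients are polynomials, because $\kappa_{i'}-\kappa_i$ is a non-negative integer. They therefore define a nonzero cocycle. We check the two hypotheses of Lemma \ref{cocycle}.

Dickson's identity gives $x^{\ell^d}=\sum_{k<d}c_kx^{\ell^k}$ for all linear forms $x$, with fixed $c_k\in S(W)$. So on forms of degree $a$, the substitution $x\mapsto x+\tau x^{\ell^d}$ equals
\[\sum_{R=(R_1,\dots,R_{d-1})}(1+\tau c_0)^{a-\sum R_k}\prod_k(\tau c_k)^{R_k}\,P^R .\]
For $m\leq\ell^{t+1-d}$, the coefficient of $\tau^m$ involves only operations of degree below $\ell^t$, and these are standard. Applying the formula to both $f_i$ and $L^{\kappa_i}$ shows that the coefficient of $\xi_d^m$ in $Z_{ii'}$ is zero. Hence $b_d=0$.

If $a_{i'}>a_i$, then $L$ divides $b_1$, so $b_1$ vanishes on lines. Suppose $a_{i'}=a_i$. By maximality, all operations of degree below $2e$ preserve the filtration. Up to a $\GL(W)$-invariant term, $b_1$ is then an entry of the matrix of $P^{\ell^t}$ on $\cN_{\leq a_i}/\cN_{<a_i}$. Its value on a line can be read from the restriction of $I/I^2$ to that line, modulo the submodule generated by $f_1,\dots,f_{j-1}$. This submodule is $\cP$-stable, as $a_j>\ell a_{j-1}$. An element of $T$ identifies the modules for any two lines, and it fixes the generators modulo those of lower degree. So $b_1$ is constant on $W\smallsetminus0$. Lemma \ref{cocycle} now gives a contradiction, which proves \eqref{standard}.

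Let $t$ be least with $2(\ell-1)\ell^t>a_j$. Then $\cP_t$ is standard, and $M\ell^{t+1-d}\geq\rho a_j$. So
\begin{equation}\label{big}
\ell^{t+1-d}\mid\kappa_i\quad\text{implies}\quad a_i\geq\rho a_j .
\end{equation}
If $a_i=a_j$, then $f_i/L^{\kappa_i}$ is $\cP_t$-invariant, so it is an $\ell^{t+1-d}$-th power by Lemma \ref{frob}. By \eqref{big}, the order of $f_i$ along each hyperplane is nonzero. Thus $L$ divides $f_i$. The sequence is regular, so this happens only for $i=j$.

Let $H$ be a hyperplane of $W$. Then $f_j|_H=0$, and hence $f_{j+1}|_H\neq0$. The restriction of $g(L)/L$ to $H$ is $g(L_H^\ell)/L_H^\ell$. It follows that $f_{j+1}|_H/L_H^{\ell\kappa_{j+1}}$ is $\cP_t$-invariant. Its degree is $\kappa_{j+1}$, so Lemma \ref{frob} and \eqref{big} give $a_{j+1}\geq\rho a_j$. This completes the induction.

Since $a_2>\ell a_1$, the ideal $(f_1)$ is $\cP$-stable. By Serre \cite{Serre}, $f_1$ is then a product of linear forms over $\F_\ell$. It is $T$-invariant, and $T$ is transitive on hyperplanes because it is transitive on lines.
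\end{proof}

\subsection{Morava $E$-theory}
Let $E$ be Morava $E$-theory for the Honda formal group of height $r$ over $\F_{\ell^r}$, and let $\Gamma$ be the automorphism group of that formal group. We need the following facts from \cite{Drinfeld,Strickland}.

The ring $D$ of Drinfeld level structures is a quotient of $E^0(BV)$. It is a complete regular local ring. Its maximal ideal $\fm$ is generated by the Euler classes $x_1,\dots,x_r$ of any basis of characters. The actions of $\Gamma$ and $\GL(V)$ on $D$ commute, and $D^{\GL(V)}=E_0$. The $\ell$-series is a unit times $\prod_\chi(z-x_\chi)$, where $\chi$ runs over all characters. So $\ell$ is a unit times $\prod_{\chi\neq0}x_\chi$. We may also write $E_0=W(\F_{\ell^r})[[u_1,\dots,u_{r-1}]]$, where $u_k$ is the coefficient of $z^{\ell^k}$ in that product.

\begin{lem}\label{lift}
There are $e_1,\dots,e_r\in D$, with $\fm$-adic initial forms $f_1,\dots,f_r$, that generate a $\Gamma$-stable ideal.
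\end{lem}

\begin{proof}
Put $H=V\rtimes\Z/\nu$. By Proposition \ref{regular}, the mod $\ell$ cohomology of the pair $(BH,X_{hH})$ is an ideal in $H^*(H)$. Both lie in cohomological degrees congruent to $0,-1,\dots,-r$ modulo $2\nu$. In degrees divisible by $2\nu$ they consist of the invariant elements of $I$ and of $S(V)$ respectively. There is no cohomology in degrees congruent to $1$, so the classes in degrees divisible by $2\nu$ are integral.

Differentials in the Atiyah--Hirzebruch spectral sequence for $BP$ have length congruent to $1$ modulo $2\nu$. So all these classes are permanent cycles. Let $\mathcal J$ be the kernel of $BP^*(BH)\to BP^*(X_{hH})$ in degrees divisible by $2\nu$. It is topologically generated by lifts $e_j$ of the $f_j$. Each $e_j$ is a power series in the $x_i$, and its terms of lowest order lift $f_j$.

The ideal $\mathcal J$ is stable under the operations $r_R$ of $BP$. For $\gamma\in\Gamma$, the composite of the orientation $\iota\colon BP\to E$ with $\gamma$ is an infinite $E_*$-linear combination of the maps $\iota r_R$. So the ideal generated by the $e_j$ in $E^0(BV)$ is $\Gamma$-stable, and so is its image in $D$.
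\end{proof}

Let $w$ be the monomial valuation on $D$ with $w(x_1)=2$ and $w(x_i)=1$ for $i>1$. The $w$-initial forms of $u_1,\dots,u_{r-1}$ are $\ell$-th powers of the Dickson invariants in $x_2,\dots,x_r$. That of $\ell$ is divisible by $x_1$. These forms are algebraically independent, so $w$ restricts to a Gauss valuation on $E_0$. The same is true of the $\fm$-adic order. We have
\[w(\ell)=\ell^r+\ell-2,\qquad\operatorname{ord}(\ell)=\ell^r-1 .\]
Call $F\in E_0$ \emph{almost constant} if $w(F-F(0))>w(F)$.

\begin{lem}\label{approx}
There is a constant $C$ with the following property. Suppose that $F\in E_0$ is nonzero and not almost constant. Suppose that for each $\gamma\in\Gamma$ there is $\beta_\gamma\in E_0$ with $w(\gamma F-\beta_\gamma F)\geq w(F)+h$. Then $h\leq C\log(2+w(F))$.
\end{lem}

\begin{proof}
Let $\cT$ be the Tate algebra of the closed polydisc with norm $|\cdot|=\ell^{-w(\cdot)/w(\ell)}$. After a finite extension of scalars and a rescaling, this is the unit polydisc and $|F|=1$. Put $\epsilon=\ell^{-h/w(\ell)}$. We may assume $\epsilon\leq|\ell|$.

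For $\gamma$ in a small open subgroup of $\Gamma$, the operator $\gamma-1$ has norm at most $|\ell|$ on $\cT$. So $\log\gamma$ is a derivation of $\cT$. By induction on $k$, the element $(\gamma-1)^kF$ is congruent modulo $F$ to an element of norm at most $|\ell|^{k-1}\epsilon$. Hence $(\log\gamma)F$ is congruent to an element of norm at most $\epsilon$.

The period map from the generic fibre of $E_0$ to $\mathbb P^{r-1}$ is \'etale and $\Gamma$-equivariant \cite{GH}. After extension of scalars, the Lie algebra of $\Gamma$ acts on $\mathbb P^{r-1}$ as $\mathfrak{gl}_r$. So the derivations $\log\gamma$ generate the module of continuous derivations of $\cT$. Every partial derivative of $F$ is therefore congruent modulo $F$ to an element of norm at most $C'\epsilon$, where $C'$ does not depend on $F$.

The reduction of $F$ is a polynomial of some degree $j$, with $1\leq j\leq w(F)$. After an integral linear change of coordinates over an unramified extension, Weierstrass preparation gives $F=\upsilon F_0$. Here $\upsilon$ is a unit, and $F_0$ has norm $1$ and is monic of degree $j$ in the first variable. Now $\partial_1F_0$ has degree below $j$, so it is the remainder of an element of norm at most $C'\epsilon$ on division by $F_0$. Its leading coefficient gives $1/j\leq|j|\leq C'\epsilon$.
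\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $m=|\GL(V)|$, and apply Proposition \ref{ratio} with $\rho=2m+1$. We may take $f_1=L_V^\kappa$. Then $f_2$ has no linear factor over $\F_\ell$. So for every $\sigma\in\GL(V)$,
\[w(\sigma e_1)\leq a_1+\kappa,\qquad w(\sigma e_2)=a_2 .\]
The initial forms of the $e_j$ are a regular sequence. So for $\gamma\in\Gamma$, Lemma \ref{lift} gives
\[\gamma e_1\in De_1+\fm^{a_2},\qquad\gamma e_2\in De_2+\fm^{a_2-a_1}e_1+\fm^{a_3}.\]
Let $F_j=\prod_\sigma\sigma e_j\in E_0$.

We have $w(F_1)\leq2ma_1$. So $F_1$ satisfies the inequality in Lemma \ref{approx} with $h=a_1$. For large $M_0$ it must therefore be almost constant. Its constant term has $\fm$-adic order at least $ma_1$, and hence
\[w(F_1)=w(F_1(0))\geq ma_1\,\frac{\ell^r+\ell-2}{\ell^r-1}=m(a_1+\kappa).\]
It follows that $w(\sigma e_1)=a_1+\kappa$ for every $\sigma$.

Consequently $F_2$ satisfies the inequality in Lemma \ref{approx} with $h=\kappa$. Its $w$-initial form has positive degree and does not involve $x_1$, so $F_2$ is not almost constant. We conclude that $\kappa\leq C\log(2+ma_2)$. Since $\kappa=a_1/\deg L_V$, the theorem follows.
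\end{proof}

\section{Marks for a free action}
Suppose that a $G$-space has the mod $p$ cohomology of $S^{2a-1}$ in degrees at most $2pa$, with Euler class $f$. Let $V$ be elementary abelian, and suppose that $f|_V$ is not nilpotent. Every reduced power of $f$ is a multiple of $f$, so $\overline{f|_V}$ is a product of linear forms \cite{Serre}. Hence
\begin{equation}\label{borel}
a=\sum\nolimits_A\Phi_A,
\end{equation}
where $A$ runs over the hyperplanes of $V$. Hyperplanes that are conjugate in $N_G(V)$ have equal marks.

We need a group of rank $r$ in which each term of \eqref{borel} can be moved to a place where Theorem \ref{B} applies. For $r=3$ the following group is modelled on a parabolic subgroup of $G_2(p)$.

\begin{ex}\label{group}
Let $p\geq5$ and $K=\F_{p^{r-2}}$. Let $U=\F_p^2$, with its determinant form $\langle\ ,\ \rangle$. On $(K\otimes U)\oplus K\oplus U$ define
\[[\alpha\otimes u,\beta\otimes v]=\alpha\beta\langle u,v\rangle\in K,\qquad[\gamma,\alpha\otimes u]=\Tr(\gamma\alpha)u\in U,\]
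where $U$ is central and $K\oplus U$ is abelian. The Jacobi identity holds because
\[\langle u,v\rangle w+\langle v,w\rangle u+\langle w,u\rangle v=0 .\]
This Lie algebra has class $3<p$, so the Campbell--Hausdorff formula makes it a group $Q$ of exponent $p$. Put $H_r=Q\rtimes\SL_2(p)$. It contains the normal elementary abelian subgroup $V=K\oplus U$ of rank $r$.
\end{ex}

\begin{lem}\label{hyper}
The group $H_r$ has $p$-rank $r$. Every hyperplane $A$ of $V$ is central in a subgroup $P>V$ of exponent $p$ with $P/A\cong(\Z/p)^2$.
\end{lem}

\begin{proof}
Let $B$ be an elementary abelian $p$-subgroup. Let $B_1$ be the image of $B\cap Q$ in $K\otimes U=K^2$, and $B_2$ the image of $B\cap V$ in $K$. The first bracket shows that $B_1$ lies in a $K$-line, so one of the two coordinates is injective on it. By the second bracket, the values of that coordinate are orthogonal to $B_2$ for the trace form. Hence $\dim B_1+\dim B_2\leq r-2$. If $B\not\leq Q$, then $|B:B\cap Q|=p$, and $B\cap U$ is fixed by a transvection, so it has rank at most one. In both cases $B$ has rank at most $r$.

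For the second statement it is enough to find an element $g\notin V$ of order $p$ that acts trivially on $A$ and on $V/A$. Then $P=V\langle g\rangle$ has class at most two and is generated by elements of order $p$.

If $A\supseteq U$, then $A=\ker\Tr(\alpha\,\cdot)\oplus U$ for some $\alpha\neq0$, and we take $g=\alpha\otimes u$ with $u\neq0$. Otherwise we move $A$. The group $Q$ acts on $V$ through all of $\Hom(K,U)$, so $A$ is conjugate to $K\oplus Z$ for a line $Z<U$. This conjugate is centralized by the transvections in $\SL_2(p)$ that fix $Z$, and any one of them will do.
\end{proof}

\subsection{Proving Theorems \ref{A} and \ref{B}}
For an actual sphere, the $A$-fixed set is again a sphere, and the Weyl group $W=P/A$ acts on it. Our space $X$ may have no fixed points, so Lemma \ref{fixed} builds a cosimplicial substitute. Its Euler class is only defined modulo a power of $L_W$. Lemma \ref{local} shows that this is enough to give the congruence.

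Keep the hypotheses of Theorem \ref{B}, and take all coefficients in $\F_p$. Let $f$ be the Euler class, and put $k=p^t$ and $N=4(p+1)k$.

\begin{lem}\label{fixed}
There is a pointed cosimplicial $W$-space $F^\bullet$ and an equivariant map $S^1\to F^\bullet$, with trivial action on $S^1$, that have the following properties.
\begin{enumerate}
\item For every proper subgroup $C<W$, we have $\pi_j\widetilde H^*_C(F^\bullet)=0$ for $0<j\leq N$. The module $\pi_0\widetilde H^*_C(F^\bullet)$ is free over $H^*(C)$ on one class $u_C$, which restricts to $u_1$.
\item If $C=V/A$ has order $p$, then $u_C$ restricts on $S^1$ to a nonzero multiple of $y^{\Phi_A}\otimes[S^1]$. Here $y$ generates $H^2(C)$, and $\Phi_A$ is computed in $V$.
\end{enumerate}
In particular, $u_1$ has degree $2\Phi_A+1$ for every choice of $V$.
\end{lem}

\begin{proof}
Let $Y=X*S^1$, pointed in $S^1$. It has the cohomology of $S^{n+2}$ in degrees at most $d=p^{N+1}(n+2)$. Its bottom class lifts to $u\in\widetilde H^{n+2}_P(Y)$, and $u$ restricts to $\pm f\otimes[S^1]$. Let $Y\to Y^\bullet$ be the truncated resolution of Appendix \ref{app}. It is functorial, so $P$ acts on it. Put $F^j=(Y^j)^{hA}$.

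We first check that $(Y^j)_{hP}\simeq BP\times Y^j$ over $BP$. Suppose that all classes of degree at most $d$ on a $P$-space $Y'$ are equivariant. The natural chain map $C_*(RY')\to\tau_{\leq d}C_*(Y')$ shows that the fundamental classes of $RY'$ are equivariant too. These classes give a splitting, and we continue by induction. For $V=A\times C$ it follows that $(F^j)_{hC}\simeq BC\times F^j$.

So $\widetilde H^*_B(Y^j)$ is free over $H^*(B)$ for each $B\leq P$, with indecomposables $\widetilde H^*(Y^j)$. Filter by the degree in $H^*(B)$ and use Lemma \ref{acyclic}. We find that $\pi_j\widetilde H_B^*(Y^\bullet)=0$ for $0<j\leq N$, and that $\pi_0$ is free on $u$.

We now use Lannes' exact functor $\Fix$, which is left adjoint to $H^*(A)\otimes-$ on unstable modules \cite{Lannes}. Since $Y^j$ is a finite product of spaces $K(\F_p,i)$ with homotopically trivial action, evaluation induces
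\[\widetilde H^*(F^j)\cong\Fix\widetilde H^*_A(Y^j).\]
Hence $\pi_j\widetilde H^*(F^\bullet)=0$ for $0<j\leq N$, and $\pi_0=\Fix(H^*(A)u)$.

Let $\mathcal M$ be an unstable module that is finitely generated over $H^*(A)$. The map $\mathcal M\to H^*(A)\otimes\Fix\mathcal M$ becomes an isomorphism on inverting the nonzero linear forms \cite{DW}. So $\Fix(H^*(A)u)$ is spanned by one class $u_1$, and $u$ maps to $h\otimes u_1$ with $h$ not nilpotent. Filtering by the degree in $H^*(C)$ now proves (1).

Evaluation $BA\times(F^j)_{hC}\to(Y^j)_{hV}$ sends $u$ to $h_Vu_C$, where $h_V\in H^*(V)$ restricts to $h$. Let $u_C$ restrict to $\zeta_C\otimes[S^1]$. Then $f|_V=\pm h_V\zeta_C$. As $f|_V$ is not nilpotent, $\zeta_C$ is a nonzero multiple of a power of $y$. Since $y$ does not divide $\bar h_V$, the exponent is $\Phi_A$.
\end{proof}

\begin{lem}\label{local}
Let $\varphi\in S(W)$ be a form of degree $a$ that is prime to $L=L_W$. If all reduced powers of $\varphi$ lie in $(\varphi,L^k)$, then $k\mid a$.
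\end{lem}

\begin{proof}
We show by induction on $j\leq t$ that $\varphi\equiv\psi_\lambda^{p^j}\pmod{\lambda^k}$ for each linear factor $\lambda$ of $L$, where $\psi_\lambda$ is a form of degree $a'=a/p^j$. Let $j<t$, and write $P^{p^j}\varphi\equiv b\varphi\pmod{L^k}$. Take coordinates $\lambda,\mu$ and invert $\mu$. Then
\[b\equiv(P^1\psi_\lambda/\psi_\lambda)^{p^j}\pmod{\lambda^k}.\]
Since $\deg b=(p-1)p^j<k$, we get $b=\beta^{p^j}$ for a form $\beta$ of degree $p-1$. It satisfies $\beta\equiv P^1\psi_\lambda/\psi_\lambda$ modulo $\lambda^{k/p^j}$, for every $\lambda$.

In particular, $\beta$ takes the value $a'$ at every nonzero point of $\F_p^2$. Its values sum to zero, so $p\mid a'$ and $\beta=0$. Now
\[P^1(\lambda^i\mu^{a'-i})=i(\lambda^{p-1}-\mu^{p-1})\lambda^i\mu^{a'-i}.\]
So $\psi_\lambda$ is a $p$-th power modulo $\lambda^{k/p^j}$, and the induction continues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
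Put $\Sigma_i=\operatorname{Tot}_i\Sigma^\infty F^\bullet$. This is a finite homotopy limit, and a spectrum with $W$-action. For $C<W$ proper, consider the spectral sequence for $H_C^*(\Sigma_i)$ that starts from the normalized complex of $\widetilde H^*_C(F^j)$, $j\leq i$. For $1\leq i\leq N$, Lemma \ref{fixed} shows that its second page lies in columns $0$ and $i$. Column $i$ maps to zero in the spectral sequence for $\Sigma_{i+1}$. Comparing the two, we obtain:
\begin{equation}\label{ghost}
\parbox{.85\textwidth}{The module $H^*(C)u_C$ embeds in $H^*_C(\Sigma_i)$. The image of $H^*_C(\Sigma_i)$ in $H^*_C(\Sigma_{i+1})$ is the image of this module.}
\end{equation}

Choose a complex character of $W$ for each of the $p+1$ possible kernels of order $p$. Let $\Omega$ be the unit sphere in the sum of $k$ copies of each. It is a $W$-CW complex of dimension $\delta=2k(p+1)-1$. Its isotropy groups are proper, they include all subgroups of order $p$, and $H_W^*(\Omega)=H^*(W)/(L^k)$. Put $M_i=H^*_W(\Omega_+\wedge\Sigma_i)$ and $m=2\Phi_A+1$.

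For $i=1$, the classes $u_C$ on the vertices of $\Omega$ extend over the $1$-skeleton. For $j\geq2$, the obstruction on a $j$-cell with isotropy $C$ lies in $H_C^{m+1-j}(\Sigma_i)$. By \eqref{ghost} it vanishes when $i$ is increased by one. So there is a class $U\in M_\delta$ of degree $m$ that restricts to the $u_C$.

For $i\geq\delta$, multiplication by $U$ is a map of cochain complexes, natural for subcomplexes of $\Omega$. Consider its mapping cone. Over a single cell, \eqref{ghost} says that passing from $i$ to $i+1$ is zero on the cohomology of the cone. Over $\Omega$ each such step therefore raises the skeletal filtration, and $\delta+1$ steps give zero. Since $2\delta+1\leq N$, the image of $M_\delta$ in $M_{2\delta+1}$ lies in $H_W^*(\Omega)U$. In particular, every reduced power of $U$ becomes a multiple of $U$.

Restrict along $\Sigma^\infty S^1\to\Sigma_i$. We get a class in $H^*(W)/(L^k)$, of cohomological degree $2\Phi_A$, that divides all its reduced powers. By Lemma \ref{fixed}(2) it is not nilpotent on any subgroup of order $p$. Lemma \ref{local} applies to its polynomial part, and gives $p^t\mid\Phi_A$.
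\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose a large prime $p$, and a prime $\nu>p+1$. By Dirichlet's theorem there is a prime $\ell$ that is a primitive root modulo $p$, is $1$ modulo $\nu$, and is $-1$ modulo every prime that is not large. Then $p\nmid\ell^d-1$ for $1\leq d\leq r$.

If $r$ is odd, then $(\ell^r-1)/(\ell-1)$ has only large prime factors and is prime to $\ell-1$. Let $T$ be the subgroup of $\F_{\ell^r}^\times$ of order $\nu(\ell^r-1)/(\ell-1)$. If $r$ is even, let $T$ be the product of $\SL_2(\ell^{r/2})$ and the scalars of order $\nu$. In both cases $T$ is transitive on the lines of $\F_\ell^r$. The group $G_1=\F_\ell^r\rtimes T$ has $\ell$-rank $r$, and it is generated by elements of order prime to $B_r$.

Let $c$ and $M_0$ be given by Theorem \ref{C}, and put $c'=c/(8(p+1)\log p)$. Let $M$ be a sufficiently large multiple of $\prod_{d\leq r}(\ell^d-1)$ that is prime to $p\ell$. In particular we require $M\geq M_0$ and $M>p/c'$. Choose the prime $q$ of Corollary \ref{div} so that it does not divide $|G_1||H_r|$. Put
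\[G=G_1\times H_r\times G_M .\]
Each of $\ell,p,q$ divides the order of just one factor, and that factor has rank $r$ there. The $\nu$-ranks of the factors are at most $2,0,1$. At any other prime each factor has rank at most one. So $G$ has rank $r$.

Suppose that $X$ is a free $G$-complex of type $(n_1,\dots,n_r)$. Corollary \ref{div} gives $n_i=2a_i-1$ with $M\mid a_i$. Theorem \ref{C} then gives $a_2\geq\exp(ca_1)$. Let $t$ be largest with $p^t\leq c'a_1$. Since $a_1\geq M$ is sufficiently large,
\[(n_1+2)\,p^{4(p+1)p^t+1}\leq p(2a_1+1)\exp(ca_1/2)<n_2 .\]

By Proposition \ref{regular}, the mod $p$ Euler class of the first sphere is not nilpotent on any elementary abelian $p$-subgroup of rank $r$ in $H_r$. So Lemma \ref{hyper} and Theorem \ref{B} give $p^t\mid\Phi_A$ for every hyperplane $A$ of $V=K\oplus U$. By \eqref{borel} we get $p^t\mid a_1$. Therefore
\[a_1\geq Mp^t>Mc'a_1/p>a_1,\]
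which is a contradiction.
\end{proof}

\appendix
\section{Truncated resolutions}\label{app}
Fix $d$ and an odd prime $p$. For a connected simplicial set $Y$, let $RY$ be the $(d+1)$-coskeleton of the affine $\F_p$-span of $Y$. This is a truncated form of the Bousfield--Kan monad \cite{BK}, and
\[RY\simeq\prod_{i=1}^dK(H_i(Y;\F_p),i).\]
The \emph{truncated resolution} of $Y$ is $Y^j=R^{j+1}Y$.

For a connected unstable algebra $K$, let $\mathbb GK$ be the free unstable algebra on the part of $K$ in degrees $1,\dots,d$. If $Y$ has finite type, then $H^*(Y^\bullet)$ is the cotriple resolution $\mathbb G^{\bullet+1}H^*(Y)$. It depends only on $H^{\leq d}(Y)$.

\begin{lem}\label{acyclic}
Let $m$ be odd and $d\geq p^{N+1}m$, with $N\geq1$. Suppose that $Y$ has the mod $p$ cohomology of $S^m$ in degrees at most $d$. Then $\pi_0H^*(Y^\bullet)=H^*(S^m)$, and $\pi_jH^*(Y^\bullet)=0$ for $0<j\leq N$.
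\end{lem}

\begin{proof}
In the category of unstable modules, $\Ext^s(\Sigma^i\F_p,\Sigma^j\F_p)=0$ for $j>p^si$. This is clear for $s=0$, and for $i=0$ since $\F_p$ is projective. In general it follows by induction from the algebraic EHP sequence \cite{Miller},
\[\Ext^s(\Omega\mathcal M,\mathcal M')\to\Ext^s(\mathcal M,\Sigma\mathcal M')\to\Ext^{s-1}(\Omega_1\mathcal M,\mathcal M').\]
Indeed, $\Omega\Sigma^i\F_p=\Sigma^{i-1}\F_p$, and $\Omega_1\Sigma^i\F_p$ is one-dimensional, in a degree less than $pi$.

So $\Sigma^m\F_p$ has a simplicial free resolution whose $j$-th term is generated in positive degrees at most $p^jm$. Apply the enveloping unstable algebra functor. It has a natural filtration whose associated graded is the symmetric algebra modulo $p$-th powers, so it preserves weak equivalences. We obtain a resolution $\mathcal L_\bullet$ of $\Lambda=H^*(S^m)$. For $j\leq N+1$, the algebra $\mathcal L_j$ is free on classes of degree at most $d$.

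Consider the bisimplicial object $\mathbb G^{i+1}\mathcal L_j$. For fixed $i$ it resolves $\mathbb G^{i+1}\Lambda$, because $\mathbb G$ factors through graded vector spaces. For fixed $j\leq N+1$ it resolves $\mathcal L_j$, by an extra degeneracy. Hence $\pi_j\mathbb G^{\bullet+1}\Lambda=\pi_j\mathcal L_\bullet$ for $j\leq N$.
\end{proof}

\end{document}
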